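\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\newcommand{\wX}{\widetilde X}
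\newcommand{\ddc}{dd^c}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Lefschetz theorem for systems of one-forms]
{A Lefschetz theorem for systems of holomorphic one-forms, and Zuo's factorization theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Lefschetz theorem for any number of holomorphic one-forms on a compact K\"ahler manifold $X$. If the foliation they define has a Zariski dense leaf, and $g:\wX\to\bC^r$ is their primitive on the universal covering, then the inverse image under $g$ of every connected open set is connected. Nothing is assumed about the locus where the forms become dependent. Simpson treated a single form in 1993. Eyssidieux treated several forms in 2004, under a hypothesis on that locus, in order to prove the reductive Shafarevich conjecture.

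As an application, we show that for a Zariski dense representation of a projective fundamental group in a semisimple group $G$ over a non-archimedean local field $K$, the foliation defined by the harmonic map to the building has algebraic leaves. The Katzarkov--Eyssidieux reduction therefore has dimension at most $\rank_KG$. This proves, in every characteristic, a statement made by Zuo in 1996, which Deng and Yamanoi had suspected to be false.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Lefschetz theorems and the Shafarevich conjecture}
Shafarevich asked whether universal coverings of projective varieties are holomorphically convex. The answer is positive for linear fundamental groups, by work of Eyssidieux \cite{Eys04}, Eyssidieux--Katzarkov--Pantev--Ramachandran \cite{EKPR12}, Deng--Yamanoi--Katzarkov \cite{DYK23} and Bakker--Brunebarbe--Tsimerman \cite{BBT24}. Counterexamples with non-linear groups appeared recently \cite{OAI26a,OAI26b}.

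The positive results have to overcome the following difficulty. Let $X$ be a projective variety, $K$ a non-archimedean local field, and $\varrho:\pi_1(X)\to G(K)$ a Zariski dense representation in a reductive group. The harmonic map of Gromov and Schoen \cite{GS92} gives holomorphic one-forms on a ramified covering of $X$, called the \emph{spectral one-forms}. They define a fibration $s_\varrho:X\to S_\varrho$, the \emph{Katzarkov--Eyssidieux reduction}, which contracts exactly the subvarieties with bounded monodromy. They also define a closed positive current $T_\varrho$ on $S_\varrho$. If the foliation cut out by these forms has transcendental leaves, then $T_\varrho$ is degenerate everywhere. This does happen when $G$ is a torus.

Zuo \cite[p.~148]{Zuo96} asserted that it does not happen for simple groups. In \cite{DYK23} his assertion is put in the following form.
\begin{enumerate}
\item[$(\spadesuit)$] \emph{If $G$ is almost simple and $\varrho$ is Zariski dense, unbounded and big, then the spectral one-forms have generic rank $\dim X$.}
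\end{enumerate}
It implies $\dim X\le\rank_KG$. In rank one this is the theorem of Gromov and Schoen that such representations come from curves. Deng and Yamanoi point out that Zuo gave no proof. They prove $(\spadesuit)$ when the monodromy of \emph{every} subvariety of $X$ has semisimple Zariski closure, and they express the opinion that the general statement is too strong; see the subsection ``A factorization theorem'' of \cite{DYK23}.

Their extra hypothesis comes from the Lefschetz theorem that they use. The aim of this paper is to prove a Lefschetz theorem with no condition on subvarieties, and to deduce that $(\spadesuit)$ is true.

\subsection{Main theorems}
Let $X$ be a compact K\"ahler manifold and $V\subset H^0(X,\Omega^1_X)$ a non-zero subspace. On the Zariski open set where the evaluation map $V\to\Omega^1_{X,x}$ has maximal rank, the common kernel of the forms in $V$ defines a foliation $\cF_V$. Integrating a basis of $V$ gives a holomorphic map $g:\wX\to\bC^r$ on the universal covering, where $r=\dim V$.

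\begin{thmx}[=Theorem \ref{thm:lefschetz}]\label{mainA}
Assume that some leaf of $\cF_V$ is contained in no proper analytic subset of $X$. Then for every non-empty connected open set $B\subset\bC^r$, the set $g^{-1}(B)\subset\wX$ is non-empty and connected.
\end{thmx}

Thus, in the maximal free abelian covering of $X$, the inverse image of an arbitrarily small ball of $\bC^r$ carries the whole fundamental group. For forms with rational real periods we can pass to the fibers.

\begin{corx}[=Corollary \ref{cor:fibers}]\label{mainB}
Let $\psi:\pi_1(X)\to\bZ^d$ be surjective, $d\geq1$, and let $h:X\to\bR^d/\bZ^d$ be a harmonic map inducing $\psi$. Assume that the foliation defined by $\partial h$ has a Zariski dense leaf. Then every fiber $M$ of $h$ is non-empty and connected, and
\[
\pi_1(M)\longrightarrow\pi_1(X)\stackrel{\psi}{\longrightarrow}\bZ^d\longrightarrow0
\]
is exact. In particular, if the inverse image of $M$ in a Galois covering of $X$ has a compact component, then the Galois group is virtually abelian.
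\end{corx}

Compact Levi-flat sets of this kind are the reason why Cousin groups are not Stein, and the counterexample of \cite{OAI26b} is built on such a group. Corollary \ref{mainB} shows, with no linearity assumption, that this obstruction forces virtually abelian monodromy.

Our second main result concerns representations.

\begin{thmx}[=Theorem \ref{thm:zuo}]\label{mainC}
Let $X$ be a projective normal variety, $K$ a non-archimedean local field of any characteristic, and $G$ a connected semisimple $K$-group. Let $\varrho:\pi_1(X)\to G(K)$ be Zariski dense.
\begin{enumerate}[label=\rm(\roman*)]
\item The generic rank of the spectral one-forms equals $\dim S_\varrho$. In particular,
\[
\dim S_\varrho\le\rank_KG\qquad\text{and}\qquad\{T_\varrho\}^{\dim S_\varrho}\cdot S_\varrho>0 .
\]
\item If $G$ is almost simple and $\varrho$ is unbounded, then $\varrho$ has finite image on a general fiber of $s_\varrho$. If $\varrho$ is moreover big, the generic rank equals $\dim X$. That is, $(\spadesuit)$ holds.
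\end{enumerate}
\end{thmx}

In positive characteristic unboundedness comes for free, and we obtain a bound for all linear representations.

\begin{corx}[=Corollary \ref{cor:charp}]\label{mainD}
Let $X$ be a smooth complex projective variety and $\varrho:\pi_1(X)\to\GL_N(k)$ a representation over a field of positive characteristic. After replacing $X$ by a finite \'etale cover, there is a fibration $X\to S$ with $\dim S\le N-1$ such that $\varrho$ has virtually solvable image on a general fiber. This image is finite if the Zariski closure of $\varrho(\pi_1(X))$ is semisimple.
\end{corx}

\subsection{Comparison with earlier work and novelty}
For $r=1$, Simpson \cite{Sim93} proved the connectedness of every fiber of $g$. Eyssidieux \cite[Proposition 5.1.7]{Eys04} extended this to $r$ generically independent forms. He assumes that the forms are \emph{perfect}, in the terminology of \cite{DYK23}, on each component of their degeneracy locus $\Sigma$. This means that they define a foliation with algebraic leaves on every subvariety of $\Sigma$. His theorem can therefore be used only in an induction over subvarieties, and the induction stops at subvarieties with toral monodromy. The results of Napier--Ramachandran \cite{NR01} and Delzant \cite{Del10} on finitely generated kernels describe $g$ at large scale. Theorem \ref{mainC} needs arbitrarily small balls.

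We do not deform the fibers of $g$ across $\Sigma$. The proof has three ingredients.
\begin{enumerate}[label=(\alph*)]
\item We run the heat flow for K\"ahler metrics that collapse the leaves. The K\"ahler identity $\|\ddc u\|_{L^2}=\|\Delta u\|_{L^2}$ forces the limit to solve the \emph{Euclidean} heat equation in the transverse variables outside $\Sigma$. So functions that are locally pulled back from $\bC^r$ can be approximated by real analytic ones (\S\ref{sec:heat}).
\item Real analytic first integrals are locally functions of a harmonic map to a real torus. Outside codimension three, the fibers of this map cannot shrink into $\Sigma$ (\S\ref{sec:closure}).
\item The components of the sets $g^{-1}(B)$ are recorded by an equivariant map to a Hilbert space, to which we apply the monodromy theorem (\S\ref{sec:proof}).
\end{enumerate}
For foliations without singularities, adiabatic limits of the heat flow and the description of leaf closures are classical; see \cite{ALK00,Mol88}. Those theories suggested (a) and (b). The new point is that the K\"ahler condition lets one dispense with any control of the singularities. The use of the Albanese variety in Proposition \ref{prop:collapse} adapts an argument of \cite{Sim93}. The passage from connectedness to the boundedness of a commutator subgroup follows \cite{Eys04,DYK23}.

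\subsection{What is not proved}
Theorem \ref{mainA} is about inverse images of open sets. Unlike the theorems of Simpson and Eyssidieux, it does not assert that the individual fibers of $g$ are connected. We prove no new case of the Shafarevich conjecture itself. In particular, the conjecture for aspherical varieties and for residually finite groups is not settled here.

\subsection*{Convention and notation}
\begin{itemize}
\item Manifolds and varieties are connected, and $\ddc=i\partial\bar\partial$.
\item A fibration is a proper surjective morphism with connected fibers.
\item The \emph{generic rank} of a space of one-forms is the maximal rank of its evaluation map.
\item A representation is \emph{big} if it has infinite image on the normalization of each positive-dimensional subvariety through a very general point.
\item Hilbert spaces are real and separable, and groups act on them by linear isometries.
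\end{itemize}

\section{Technical preliminary}

\subsection{Dense systems of one-forms}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$. We shall use the hypothesis of Theorem \ref{mainA} only through two of its consequences.

\begin{dfn}\label{def:dense}
Let $V\subset H^0(X,\Omega^1_X)$ be non-zero, with basis $\alpha_1,\dots,\alpha_r$, and put $\Theta:=\alpha_1\wedge\dots\wedge\alpha_r$. We call $V$ \emph{dense} if the following hold.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} $\Theta\neq0$, and every holomorphic one-form $\beta$ with $\beta\wedge\Theta=0$ lies in $V$.
\item\label{D2} There is no non-constant holomorphic map $f:X\to A$ to a compact complex torus with $f^*H^0(A,\Omega^1_A)\subset V$.
\end{enumerate}
\end{dfn}

If $V$ is dense then $r<n$. Otherwise \ref{D1} would give $V=H^0(X,\Omega^1_X)$, and the Albanese map would violate \ref{D2}.

\begin{lem}\label{lem:dense}
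Let $V\neq0$. Assume that $\cF_V$ has a Zariski dense leaf, or that $X$ is projective and no non-constant rational function is constant on the leaves of $\cF_V$. Then $V$ is dense.
\end{lem}

\begin{proof}
Choose a maximal family $\alpha_1,\dots,\alpha_r\in V$ with non-zero product $\Theta$. If $\beta\wedge\Theta=0$, then $\beta=\sum c_j\alpha_j$ for meromorphic functions $c_j$. Since all these forms are closed, $\sum dc_j\wedge\alpha_j=0$, and so $dc_j\wedge\Theta=0$ for each $j$. Thus the $c_j$ are constant on leaves, hence constant. This shows that the $\alpha_j$ form a basis of $V$, and it proves \ref{D1}.

A map $f$ as in \ref{D2} is constant on leaves. This is impossible if a leaf is Zariski dense. If $X$ is projective, then $f(X)$ carries non-constant rational functions, which is impossible as well.
\end{proof}

Until the end of \S\ref{sec:proof} we fix a dense $V$ with basis $\alpha_1,\dots,\alpha_r$, and we put
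\[
\Sigma:=\{\Theta=0\},\quad X^\circ:=X\setminus\Sigma,\quad
\omega_0:=i\sum_j\alpha_j\wedge\bar\alpha_j,\quad
\mu:=\binom nr\omega_0^r\wedge\omega^{n-r}.
\]
Then $\mu$ is a volume form on $X^\circ$, and $\cF:=\cF_V$ is a foliation of $X^\circ$ without singularities. The inverse image $\wX^\circ\subset\wX$ of $X^\circ$ is connected, and $g$ is a submersion on it. The group $\pi_1(X)$ changes $g$ by translations, which form the period group $\Pi\subset\bC^r$.

A map $u$ on $\wX^\circ$ is \emph{basic} if it is locally of the form $u_0\circ g$, and \emph{basic analytic} if the maps $u_0$ are real analytic. We use the same words on $X^\circ$. For a multi-index $I$ in the real coordinates of $\bC^r$, we put $\partial^Iu:=(\partial^Iu_0)\circ g$. This is well defined on $\wX^\circ$, and it is equivariant if $u$ is.

\subsection{Integration along the leaves}

\begin{lem}\label{lem:stokes}
Let $f\in L^2(X^\circ,\mu)$ be of class $C^1$ on almost every plaque of $\cF$, with leafwise differential $d_\cF f\in L^2(\mu)$. For every smooth one-form $\gamma$ on $X$,
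\[
\int_{X^\circ}(d_\cF f\wedge\gamma+f\,d\gamma)\wedge\omega_0^r\wedge\omega^{n-r-1}=0 .
\]
The same holds if $f$ and $\gamma$ take values in a flat Hilbert bundle and are paired by the inner product.
\end{lem}

\begin{proof}
If $f$ has compact support in $X^\circ$, use a partition of unity by foliation charts, then Fubini's theorem and Stokes' theorem on the plaques. In general, since $\Sigma$ is a proper analytic subset, there are $\eta_j\in C_c^\infty(X^\circ)$ with $0\le\eta_j\le1$, $\eta_j\to1$ pointwise and $\int_X|d\eta_j|^2\omega^n\to0$. Apply the first case to $\eta_jf$. Only leafwise components survive multiplication by $\omega_0^r$. So the error is at most $C\int|f|\,|d\eta_j|\,\mu$, which tends to zero.
\end{proof}

\subsection{The rational part of a system}\label{sec:rational}
A real linear form $\ell$ on $\bC^r$ gives a closed form $\ell(dg)=\re\alpha$ on $X$, with $\alpha\in V$. This identifies the real dual of $\bC^r$ with a subspace $\re V\subset H^1(X,\bR)$. Choose a basis $\ell_1,\dots,\ell_k$ of $\re V\cap H^1(X,\bZ)$; the case $k=0$ is allowed. Let $W$ be its real span, and put
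\[
\lambda:=(\ell_1,\dots,\ell_k):\bC^r\to\bR^k,\qquad U:=\ker\lambda .
\]
The $\ell_i$ generate a saturated subgroup of $H^1(X,\bZ)$, so $\lambda$ is surjective and $\lambda(\Pi)=\bZ^k$. This subgroup consists of all linear forms that are integral on $\Pi$. By duality,
\begin{equation}\label{eq:closure}
\overline\Pi=\lambda^{-1}(\bZ^k).
\end{equation}
The map $\lambda\circ g$ descends to a real analytic map
\[
\varphi:X\to\bT:=\bR^k/\bZ^k,
\]
which is a submersion on $X^\circ$. Put $m:=2n-k$.

We use Hardt's triviality theorem for subanalytic maps \cite[Chapter 9]{vdD98}. It gives a finite subanalytic stratification of $\bT$ by connected real analytic submanifolds, such that the pair $(X,\Sigma)$ is subanalytically trivial over each stratum. We may assume that $\varphi$ is a submersion over the open strata. For $t$ in a stratum $\sigma$ we then have
\begin{equation}\label{eq:dim}
\dim_\bR\big(\Sigma\cap\varphi^{-1}(t)\big)\le 2n-2-\dim\sigma .
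\end{equation}

Points of the open strata are called \emph{general}. A \emph{general component} is a connected component $M$ of a fiber of $\varphi$ over a general point. It is a compact orientable manifold of dimension $m$. By \eqref{eq:dim}, $M\cap\Sigma$ has codimension at least two in $M$. Hence $M\cap X^\circ$ is connected and dense in $M$.

Let $E\subset\bT$ be the union of the strata of dimension at most $k-3$, and let
\[
\Omega:=\{z\in\bC^r\mid\lambda(z)\bmod\bZ^k\notin E\}.
\]
The complement of $\Omega$ is closed and subanalytic, of codimension at least three. So $\Omega$ is connected and simply connected.

\subsection{Harmonic maps and spectral one-forms}
Let $G$ be a connected semisimple group over a non-archimedean local field $K$. Let $\Delta(G)$ be its Bruhat--Tits building, $\bA$ a model apartment and $W_{\rm aff}$ the affine Weyl group. Recall that $\dim\bA=\rank_KG$. There is a continuous \emph{type map} $\tau:\Delta(G)\to\bA/W_{\rm aff}$, which restricts on each apartment to the quotient map.

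We need the following results of Gromov--Schoen \cite[\S\S6--7]{GS92}, Katzarkov \cite{Kat97} and Eyssidieux \cite[\S3.3]{Eys04}; see also \cite{CDY22}. They depend only on the building, and hold in any characteristic, as used in \cite{DY24}.

\begin{thm}\label{thm:KE}
Let $X$ be a smooth projective variety and let $\varrho:\pi_1(X)\to G(K)$ be Zariski dense.
\begin{enumerate}[label=\rm(\roman*)]
\item There is a locally Lipschitz $\varrho$-equivariant map $u:\wX\to\Delta(G)$. Outside a closed set of Hausdorff codimension at least two, $u$ is locally a pluriharmonic map into an apartment.
\item There are a smooth projective variety $X'$, a generically finite surjective morphism $X'\to X$, and a subspace $V\subset H^0(X',\Omega^1_{X'})$, the span of the spectral one-forms. On some non-empty open set where {\rm(i)} applies, $V$ is spanned by the $(1,0)$-parts of the differentials of the affine coordinates of $u$.
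\item Let $a:X'\to A$ be the partial Albanese morphism of $V$. Then $V\subset a^*H^0(A,\Omega^1_A)$ and $\dim a(X')=\dim S_\varrho$. For a morphism $f:Z\to X'$ from a smooth projective variety, the following are equivalent: $f^*V=0$; the map $a\circ f$ is constant; the image of $\pi_1(Z)$ in $G(K)$ is bounded.
\end{enumerate}
\end{thm}

The next lemma is a variant of \cite[Lemma 5.3]{CDY22}. We include the proof to cover all characteristics.

\begin{lem}\label{lem:normal}
Let $H$ be a connected semisimple $K$-group and $\Gamma\subset H(K)$ a subgroup. If $\Gamma$ has a normal subgroup $\Upsilon$ that is bounded and Zariski dense in $H$, then $\Gamma$ is bounded.
\end{lem}

\begin{proof}
The fixed set of $\Upsilon$ in $\Delta(H)$ is non-empty, closed, convex and $\Gamma$-invariant. Suppose that it is unbounded. Since $\Delta(H)$ is locally compact, it then contains a ray. So $\Upsilon$ fixes a point at infinity and lies in a proper parabolic subgroup, which contradicts Zariski density. Hence $\Gamma$ preserves a bounded set.
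\end{proof}

\section{The heat flow on the space of leaves}\label{sec:heat}
The goal of this section is the following approximation result. Of the density of $V$, it uses only $\Theta\ne0$ and $1\le r<n$.

\begin{prop}\label{prop:heat}
Let $\pi_1(X)$ act on a Hilbert space $\cH$, and let $F:\wX\to\cH$ be equivariant. Assume that near every point of $\wX$ we can write $F=F_0\circ g$, with $F_0$ smooth on an open subset of $\bC^r$. Then there are a constant $C$ and equivariant basic analytic maps $u_s:\wX^\circ\to\cH$, for $0<s<1$, such that $|u_s-F|\le Cs$.
\end{prop}

\begin{proof}
We regard equivariant maps as sections of a flat Hilbert bundle on $X$. Constants $C$ do not depend on $\ep$ or $s$.

\smallskip\noindent\emph{Step 1: uniform estimates.}
For $0<\ep\le1$ put
\[
\omega_\ep:=\omega_0+\ep\omega,\qquad
\Delta_\ep:=\tr_{\omega_\ep}\ddc,\qquad
\mu_\ep:=\ep^{r-n}\omega_\ep^n .
\]
Since $\omega_0^{r+1}=0$, we have $\mu\le\mu_\ep\le\mu_1$, and $\mu_\ep\to\mu$ smoothly as $\ep\to0$. Locally $\ddc F$ is a combination of the forms $\alpha_j\wedge\bar\alpha_l$ with bounded coefficients. As $\omega_0\le\omega_\ep$, this gives $|\Delta_\ep F|\le C$.

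Let $v_\ep(s):=e^{s\Delta_\ep}F$, obtained by integrating $F$ against the heat kernel of $(\wX,\omega_\ep)$. It is smooth and equivariant. The kernel is positive of total mass one, and $\Delta_\ep v_\ep=e^{s\Delta_\ep}\Delta_\ep F$. Hence
\begin{equation}\label{eq:sup}
|v_\ep|\le C,\qquad|\Delta_\ep v_\ep|\le C,\qquad|v_\ep(s)-F|\le Cs .
\end{equation}
Integration by parts on $X$ gives $\int_X|dv_\ep|^2_{\omega_\ep}\mu_\ep\le C$. On the tangent bundle $T\cF$ we have $\omega_\ep=\ep\omega$. Therefore
\begin{equation}\label{eq:vertical}
\int_{X^\circ}|d_\cF v_\ep|_\omega^2\,\mu\le C\ep .
\end{equation}

For a real $(1,1)$-form $\gamma$ one has the pointwise identity
\[
n(n-1)\,\gamma\wedge\gamma\wedge\omega_\ep^{n-2}
=\big((\tr_{\omega_\ep}\gamma)^2-|\gamma|^2_{\omega_\ep}\big)\,\omega_\ep^n .
\]
Apply it to $\gamma=\ddc v_\ep$, pairing the coefficients by the inner product. The left side is exact on $X$, because $\omega_\ep$ is closed. Thus
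\begin{equation}\label{eq:hessian}
\int_X|\ddc v_\ep|^2_{\omega_\ep}\,\mu_\ep=\int_X|\Delta_\ep v_\ep|^2\mu_\ep\le C .
\end{equation}

\smallskip\noindent\emph{Step 2: the limit equation.}
On $X^\circ$, let $w_\ep$ be the trace of $\ddc v_\ep|_{T\cF}$ with respect to $\omega_\ep|_{T\cF}$. Equivalently,
\begin{equation}\label{eq:w}
w_\ep\,\mu=\frac{n-r}{\ep}\binom nr\ddc v_\ep\wedge\omega_0^r\wedge\omega^{n-r-1}.
\end{equation}
We have $|w_\ep|^2\le n|\ddc v_\ep|^2_{\omega_\ep}$. By \eqref{eq:hessian} and $\mu\le\mu_\ep$, the $w_\ep$ are bounded in $L^2(\mu)$.

Now expand $\omega_\ep^{n-1}$ in the heat equation $\partial_sv_\ep\,\mu_\ep=n\ep^{r-n}\ddc v_\ep\wedge\omega_\ep^{n-1}$. We get
\begin{equation}\label{eq:expand}
\partial_sv_\ep\,\mu_\ep=w_\ep\,\mu
+r\binom nr\ddc v_\ep\wedge\omega_0^{r-1}\wedge\omega^{n-r}
+\ep\,\ddc v_\ep\wedge\Psi_\ep ,
\end{equation}
where $\Psi_\ep$ is a polynomial in $\ep$, $\omega_0$ and $\omega$.

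Along a sequence $\ep\to0$, the sections $v_\ep$ and $w_\ep$ converge weakly in $L^2((0,1)\times X^\circ,ds\,\mu)$ to sections $v$ and $w$. By \eqref{eq:vertical}, $d_\cF v=0$. So in each foliation chart $v=v_0(s,g)$ for a bounded function $v_0$. The last term of \eqref{eq:expand} tends to zero as a distribution, because the $v_\ep$ are uniformly bounded. Passing to the limit and dividing by $\mu$, we obtain in each chart
\begin{equation}\label{eq:limit}
w=\Big(\partial_sv_0-\sum_j\frac{\partial^2v_0}{\partial z_j\partial\bar z_j}\Big)(s,g)
\end{equation}
in the sense of distributions. In particular, the $L^2$ section $w$ is locally a function of $(s,g)$.

\smallskip\noindent\emph{Step 3: we prove that $w=0$.}
Fix $\ep$. For almost every $s$, the section $w(s)$ lies in $L^2(\mu)$ and is constant on almost every plaque. Apply Lemma \ref{lem:stokes} to $f=w(s)$ and $\gamma=d^cv_\ep(s)$. By \eqref{eq:w} it gives $\int\langle w(s),w_\ep(s)\rangle\,\mu=0$. Integrating in $s$ and letting $\ep\to0$, we find $\|w\|^2=0$.

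So by \eqref{eq:limit}, each $v_0$ is a bounded weak solution of the Euclidean heat equation. It is therefore smooth, and real analytic in $z$ for each $s$. Indeed, the usual interior estimates apply to $\langle v_0,e\rangle$ uniformly in the unit vector $e\in\cH$. The last inequality of \eqref{eq:sup} is preserved under weak limits. The maps $u_s:=v(s)$ have the required properties.
\end{proof}

\section{Closures of the leaves}\label{sec:closure}
We keep the notation of \S\ref{sec:rational}.

\subsection{Real analytic first integrals}

\begin{prop}\label{prop:ergodic}
Every basic analytic function $q:X^\circ\to\bR$ is locally constant on the fibers of $\varphi|_{X^\circ}$. In particular, $q$ is constant on $M\cap X^\circ$ for each general component $M$.
\end{prop}

\begin{proof}
Let $U'\subset\bC^r$ be the real subspace of vectors $\xi$ with $\partial_\xi q\equiv0$. We have to show that $U\subset U'$, and we may assume $U'\ne\bC^r$. Let $\cG$ be the real foliation of $X^\circ$ defined by the closed forms $\ell(dg)$, where $\ell$ runs over the linear forms vanishing on $U'$. Its leaves are unions of leaves of $\cF$, and it has no holonomy. All the functions $\partial^Iq$ are constant on its leaves.

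Fix $x\in X^\circ$. If $\partial_\xi\partial^Iq(x)=0$ for all $I$, then $\xi\in U'$, since $q$ is analytic and $X^\circ$ is connected. So finitely many of the $\partial^Iq$ define an embedding of a small transversal $S$ to $\cG$ through $x$. Hence each leaf of $\cG$ meets $S$ at most once.

For $y\in S$ let $L_y$ be the leaf of $\cG$ through $y$, and let $\Lambda_y$ be the image of $H_1(L_y,\bQ)$ in $H_1(X,\bQ)$. A loop in $L_y$ deforms to loops in the nearby leaves. Choosing $y$ with $\dim\Lambda_y$ maximal and shrinking $S$ around it, we may assume that $\Lambda_y=\Lambda$ is independent of $y$.

\begin{claim}\label{claim:rational}
Every class in $H^1(X,\bQ)$ that vanishes on $\Lambda$ belongs to $W$.
\end{claim}

\begin{proof}
Represent the class by $\re\beta$, with $\beta$ a holomorphic one-form. On the open set $N:=\bigcup_{y\in S}L_y$ define
\[
h(x):=\int_y^x\re\beta\qquad(x\in L_y),
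\]
the integral being taken along a path in $L_y$. This is a well-defined continuous function, and $d_\cF h=\re\beta|_{T\cF}$. Let $f$ be $\arctan h$ on $N$ and zero elsewhere. As $N$ is a union of leaves of $\cF$, Lemma \ref{lem:stokes} applies to $f$ and $\gamma=\im\beta$. It gives
\[
\int_N\frac{i\beta\wedge\bar\beta\wedge\omega_0^r\wedge\omega^{n-r-1}}{1+h^2}=0 .
\]
The integrand is non-negative. So $\beta\wedge\Theta$ vanishes on $N$, and therefore on $X$. By \ref{D1}, $\beta\in V$. The class is thus a rational class in $\re V$.
\end{proof}

If $\ell$ vanishes on $U'$, then $\ell(dg)$ vanishes on the leaves $L_y$, so its class vanishes on $\Lambda$. The annihilator of $\Lambda$ is spanned by rational classes. By Claim \ref{claim:rational}, $\ell\in W$, so $\ell$ vanishes on $U$. This proves $U\subset U'$.
\end{proof}

\subsection{General components do not shrink into the degeneracy locus}

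\begin{prop}\label{prop:collapse}
For every compact set $L\subset\bT\setminus E$ there is a compact set $P\subset X^\circ$ that meets every general component lying over a point of $L$.
\end{prop}

\begin{proof}
For $t\in\bT$ put $Q_t:=\Sigma\cap\varphi^{-1}(t)$. Suppose that the proposition is false. Then there is $t_0\in L$ such that every neighborhood of $Q_{t_0}$ in $X$ contains a general component. The compact subanalytic set $Q_{t_0}$ is a deformation retract of one of its neighborhoods. So there is a general component $M$ with
\begin{equation}\label{eq:class}
[M]\in\im\big[H_m(Q_{t},\bR)\to H_m(X,\bR)\big]
\end{equation}
for $t=t_0$. Let $\sigma$ be the stratum containing $t_0$. By triviality over $\sigma$, \eqref{eq:class} holds for all $t\in\sigma$.

\smallskip\noindent\emph{Step 1: we have $\dim\sigma=k-2$.}
Choose a constant $(2r-k)$-form on $\bC^r$ that restricts to a volume form on $U$. Its pullback by $g$ descends to a closed form $\nu$ on $X$. On $M\cap X^\circ$, the differential of $g$ identifies $TM/T\cF$ with $U$. Since $M\cap X^\circ$ is connected, we can orient $M$ so that $\nu\wedge\omega^{n-r}$ is positive on it. In particular $[M]\neq0$, so $\dim Q_{t_0}\ge m$. By \eqref{eq:dim}, $\dim\sigma\le k-2$. Equality holds because $t_0\notin E$.

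\smallskip\noindent\emph{Step 2: construction of a quotient of the Albanese torus.}
Put $\Sigma_\sigma:=\Sigma\cap\varphi^{-1}(\sigma)$. Let $\Sigma'_\sigma$ be the set of points near which $\Sigma$ is a smooth complex hypersurface contained in $\Sigma_\sigma$. The subanalytic set $\Sigma_\sigma\setminus\Sigma'_\sigma$ has dimension less than $2n-2$. So we can choose $t\in\sigma$ with
\[
\dim(Q_t\setminus\Sigma'_\sigma)<m .
\]

Take a non-zero linear form on $\bR^k$ that vanishes on $T_t\sigma$. Its composition with $d\varphi$ is $\re\alpha$ for some non-zero $\alpha\in V$. For $x\in Q_t\cap\Sigma'_\sigma$, the form $\re\alpha$ vanishes on the complex vector space $T_x\Sigma$. Hence so does $\alpha$.

Consider the points $x$ at which $\Sigma$ is a smooth hypersurface and $\alpha|_{T_x\Sigma}=0$, and let $Z$ be the closure of this set. Then $Z$ is a compact analytic set containing $Q_t\cap\Sigma'_\sigma$, and $\alpha$ restricts to zero on its smooth locus. Translate the image in $\Alb(X)$ of each irreducible component of $Z$ so that it passes through the origin, and let $B$ be the subtorus that these translates generate. The invariant form corresponding to $\alpha$ vanishes on $B$, so $A:=\Alb(X)/B$ is not a point. The induced map $f:X\to A$ is non-constant, and $f(Z)$ is finite.

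\smallskip\noindent\emph{Step 3: conclusion.}
Let $\beta\in f^*H^0(A,\Omega_A^1)$. It restricts to zero on the smooth $m$-dimensional part of $Q_t$. So the closed form
\[
\nu\wedge i\beta\wedge\bar\beta\wedge\omega^{n-r-1}
\]
has integral zero on every subanalytic $m$-cycle in $Q_t$. By \eqref{eq:class}, its integral over $M$ is zero. The same holds for the general components near $M$, which are homologous to $M$ and fill an open subset of $X$. On these components the form is non-negative, and it is positive at each point of $X^\circ$ where $\beta|_{T\cF}\neq0$. Therefore $\beta\wedge\Theta$ vanishes on an open set, hence on $X$. By \ref{D1}, $\beta\in V$. This contradicts \ref{D2}.
\end{proof}

\section{Proof of the Lefschetz theorem}\label{sec:proof}

\subsection{Analytic continuation of basic maps}

\begin{prop}\label{prop:continuation}
Let $V$ be dense.
\begin{enumerate}[label=\rm(\roman*)]
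\item Let $\pi_1(X)$ act on a Hilbert space $\cH$, and let $u:\wX^\circ\to\cH$ be equivariant and basic analytic. If $x,y\in\wX^\circ$ satisfy $g(x)=g(y)\in\Omega$, then $u(x)=u(y)$.
\item We have $\Omega\subset g(\wX^\circ)$.
\end{enumerate}
\end{prop}

\begin{proof}
The functions $q_{IJ}:=\langle\partial^Iu,\partial^Ju\rangle$ descend to basic analytic functions on $X^\circ$. Let $v$ be a germ at $z\in\bC^r$ of a real analytic map to $\cH$. We call $v$ \emph{admissible} if there is a point $x\in X^\circ$, called a \emph{witness}, such that
\[
\varphi(x)=\lambda(z)\bmod\bZ^k,\qquad
\langle\partial^Iv(z),\partial^Jv(z)\rangle=q_{IJ}(x)\quad\text{for all }I,J .
\]
Every germ $u_0$ with $u=u_0\circ g$ near a point of $\wX^\circ$ is admissible.

\begin{claim}\label{claim:radius}
For each compact set $L'\subset\Omega$ there is $\delta>0$ with the following property. Every admissible germ at a point $z\in L'$ extends analytically to the ball $B(z,\delta)$, and all germs of the extension are admissible.
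\end{claim}

\begin{proof}
Let $v$ be admissible at $z$ with witness $x$, and lift $x$ to $\tilde x\in\wX^\circ$. For some $\delta(x)>0$ there is a holomorphic map $\theta:B(0,\delta(x))\to\wX^\circ$ with $\theta(0)=\tilde x$ and $g(\theta(\zeta))=g(\tilde x)+\zeta$. One can choose $\delta(x)$ bounded below on each compact subset of $X^\circ$.

The families $(\partial^Iu(\tilde x))_I$ and $(\partial^Iv(z))_I$ have the same Gram matrix. So there is a linear isometry $\iota$, defined on the closed span of the first family, that carries it to the second. By analyticity $u\circ\theta$ takes its values in this span. The formula
\[
v(z+\zeta):=\iota\big(u(\theta(\zeta))\big)
\]
extends $v$ to $B(z,\delta(x))$. Its germ at $z+\zeta$ is admissible, with witness $\theta(\zeta)$.

It remains to make the radius uniform. Let $L\subset\bT\setminus E$ be a compact neighborhood of the image of $L'$, and let $P$ be given by Proposition \ref{prop:collapse}. By the above, we may move $z$ by an arbitrarily small amount so that $\varphi(x)$ is a general point of $L$. Then $x$ lies on a general component $M$, which meets $P$. By Proposition \ref{prop:ergodic}, each $q_{IJ}$ is constant on $M\cap X^\circ$. So any point of $M\cap P$ is a witness too. We can take $\delta:=\frac12\inf_{x\in P}\delta(x)$.
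\end{proof}

Start from the germ $u_0$ given by a point of $\wX^\circ\cap g^{-1}(\Omega)$. By Claim \ref{claim:radius}, it can be continued analytically along every path in $\Omega$, through admissible germs. Since $\Omega$ is simply connected, it extends to a real analytic map $\hat u:\Omega\to\cH$.

The set $\wX^\circ\cap g^{-1}(\Omega)$ is connected, because its complement in $\wX^\circ$ has codimension at least three. On it, $u$ and $\hat u\circ g$ are analytic and agree near one point. Hence they are equal, which proves (i).

Apply the construction to $u=0$. All germs of $\hat u$ have witnesses, so $\bT\setminus E\subset\varphi(X^\circ)$. The set $g(\wX^\circ)$ is open and invariant under $\Pi$, hence under $\overline\Pi$. Now (ii) follows from \eqref{eq:closure}.
\end{proof}

\subsection{Connectedness}
By Lemma \ref{lem:dense}, the following statement contains Theorem \ref{mainA}.

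\begin{thm}\label{thm:lefschetz}
Let $X$ be a compact K\"ahler manifold and let $V\subset H^0(X,\Omega^1_X)$ be dense. Then $g^{-1}(B)$ is non-empty and connected for every non-empty connected open set $B\subset\bC^r$.
\end{thm}

\begin{proof}
\emph{Step 1: a map to a Hilbert space that records components.}
Fix $\delta>0$ and a non-zero smooth function $\chi\ge0$ with compact support in $B(0,\delta/2)$. For $b\in\bC^r$, write $x\sim_by$ if $x$ and $y$ lie in the same component of $g^{-1}(B(b,\delta))$. For fixed $x,y$ this is an open condition on $b$. Put
\[
\kappa(x,y):=\int_{\{b\,\mid\,x\sim_by\}}\chi(g(x)-b)\,\chi(g(y)-b)\,db .
\]
This kernel is invariant under $\pi_1(X)$. It is positive semidefinite. Indeed, for each $b$ the integrand of $\sum c_ic_j\kappa(x_i,x_j)$ is a sum of squares, one for each component of $g^{-1}(B(b,\delta))$. Hence there are a Hilbert space $\cH$ with an action of $\pi_1(X)$, and an equivariant map $F:\wX\to\cH$ whose image spans a dense subspace, such that
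\[
\langle F(x),F(y)\rangle=\kappa(x,y).
\]

Let $O\subset\wX$ be a connected open set such that $g(O)$ has diameter less than $\delta/2$. If $x\in O$ and $\chi(g(x)-b)\ne0$, then $O\subset g^{-1}(B(b,\delta))$. So for $x,y\in O$ the condition $x\sim_by$ can be dropped from the integral. Thus $F|_O$ is obtained from the map $x\mapsto\chi(g(x)-\cdot)\in L^2(\bC^r)$ by a linear isometry of closed spans. It follows that $\cH$ is separable, and that $F|_O=F_0\circ g$ with $F_0$ smooth.

\smallskip\noindent\emph{Step 2: two points with the same image are joined in every tube.}
Let $x,y\in\wX^\circ$ with $z:=g(x)=g(y)\in\Omega$. Apply Proposition \ref{prop:heat} to $F$. By Proposition \ref{prop:continuation}(i), $u_s(x)=u_s(y)$ for all $s$. Letting $s\to0$ gives $F(x)=F(y)$, so $\kappa(x,y)=\kappa(x,x)>0$. Therefore $x\sim_by$ for some $b\in B(z,\delta)$. Hence $x$ and $y$ lie in one component of $g^{-1}(B(z,2\delta))$. Here $\delta>0$ was arbitrary.

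\smallskip\noindent\emph{Step 3: conclusion.}
The set $B\cap\Omega$ is non-empty and connected. Let $z\in B\cap\Omega$. By Proposition \ref{prop:continuation}(ii), the set $\wX^\circ\cap g^{-1}(z)$ is non-empty. By Step 2 it lies in a single component $c(z)$ of $g^{-1}(B)$. Since $g$ has local sections through the points of $\wX^\circ$, the function $c$ is locally constant, hence constant. Every component of $g^{-1}(B)$ is open, so it meets the dense set $\wX^\circ\cap g^{-1}(\Omega)$. There is thus only one component.
\end{proof}

\begin{rem}
Condition \ref{D2} cannot be dropped. Let $X$ be a double covering of an elliptic curve, with genus at least two, and let $V$ be spanned by the pullback of the invariant form. Then $g^{-1}(B)$ is disconnected for a small general disc $B$. In this example \ref{D1} fails as well. To keep \ref{D1}, let $X$ be a double covering of an abelian surface branched along a smooth very ample curve, and let $V=H^0(X,\Omega^1_X)$. Then $g$ has degree two.
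\end{rem}

\begin{cor}\label{cor:fibers}
Let $\psi:\pi_1(X)\to\bZ^d$ be surjective, and let $h:X\to\bR^d/\bZ^d$ be a harmonic map inducing it. Assume that the span $V$ of the components of $\partial h$ is dense. Then every fiber $M$ of $h$ is non-empty and connected, and $\pi_1(M)$ maps onto $\ker\psi$. If the inverse image of $M$ in a Galois covering with group $\Gamma$ has a compact component, then $\Gamma$ is virtually abelian.
\end{cor}

\begin{proof}
The lift $\tilde h:\wX\to\bR^d$ is the composition of $g$ with a surjective real affine map. By Theorem \ref{thm:lefschetz}, the inverse image under $\tilde h$ of any ball is non-empty and connected. So for each small ball $B$ around a point $t$ of the torus, $h^{-1}(B)$ is non-empty and connected, and its fundamental group maps onto $\ker\psi$.

The fiber $M=h^{-1}(t)$ is the decreasing intersection of the closures of these sets. Hence it is non-empty and connected. For small $B$, the set $h^{-1}(B)$ lies in a neighborhood that deformation retracts onto $M$. So $\pi_1(M)$ maps onto $\ker\psi$.

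Under the last hypothesis, $\ker\psi$ has finite image in $\Gamma$. Then $\Gamma$ is finitely generated and finite-by-abelian, hence virtually abelian.
\end{proof}

\section{Factorization theorems}

\subsection{Algebraicity of the spectral foliation}

\begin{thm}\label{thm:zuo}
Let $X$ be a projective normal variety, $G$ a connected semisimple group over a non-archimedean local field $K$, and $\varrho:\pi_1(X)\to G(K)$ a Zariski dense representation.
\begin{enumerate}[label=\rm(\roman*)]
\item The generic rank of the spectral one-forms is $\dim S_\varrho$. Hence $\dim S_\varrho\le\rank_KG$ and $\{T_\varrho\}^{\dim S_\varrho}\cdot S_\varrho>0$.
\item If $G$ is almost simple and $\varrho$ is unbounded, then $\varrho$ has finite image on a general fiber of $s_\varrho$. If $\varrho$ is moreover big, then $\dim S_\varrho=\dim X$.
\end{enumerate}
\end{thm}

\begin{proof}
A desingularization of a normal variety is surjective on fundamental groups and does not change $S_\varrho$. So we may assume that $X$ is smooth. We use the notation of Theorem \ref{thm:KE}, and we also write $u$ for the induced map on the universal covering $\wX'$ of $X'$.

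\smallskip\noindent\emph{Step 1: the harmonic map is a folding of a primitive of $V$.}
By Theorem \ref{thm:KE}(ii), there is a map $\phi:\wX'\to\bA$ whose coordinates have differentials in $\re V$, and which agrees with $u$ on some open set after an apartment is identified with $\bA$. We claim that
\begin{equation}\label{eq:fold}
\tau\circ u=\phi\bmod W_{\rm aff}\qquad\text{on }\wX' .
\end{equation}
Let $R\subset\wX'$ be the set where $X'\to X$ is \'etale and $u$ is locally a pluriharmonic map into an apartment. Its complement has Hausdorff codimension at least two, so $R$ is connected and dense. Let $p$ be a $W_{\rm aff}$-invariant trigonometric polynomial on $\bA$. Then $p\circ\tau\circ u$ and $p\circ\phi$ are real analytic on $R$ and agree on an open set. So they agree on $R$, and by continuity on $\wX'$. Such polynomials separate the orbits of $W_{\rm aff}$, and \eqref{eq:fold} follows.

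\smallskip\noindent\emph{Step 2: dense systems have bounded commutators.}
For a morphism $f:Z\to X'$ from a smooth projective variety, let $\Gamma_Z$ denote the image of $\pi_1(Z)$ in $G(K)$.

\begin{claim}\label{claim:commutator}
If $f^*V$ is dense, then $[\Gamma_Z,\Gamma_Z]$ is bounded.
\end{claim}

\begin{proof}
Pull $u$ and $\phi$ back to the universal covering $\widetilde Z$, and let $y\in\bA$ be a value of $\phi$ there. Choose $\ep>0$ so that distinct points of the orbit $W_{\rm aff}\,y$ are more than $3\ep$ apart. Any two points of $\Delta(G)$ lie in a common apartment. So distinct points of $\Delta(G)$ of the same type as $y$ are also more than $3\ep$ apart.

On $\widetilde Z$, the map $\phi$ is a real affine function of the primitive $g$ of $f^*V$. By Theorem \ref{thm:lefschetz}, $O:=\phi^{-1}(B(y,\ep))\subset\widetilde Z$ is connected. By \eqref{eq:fold}, each point of $u(O)$ is within $\ep$ of a point of the same type as $y$. Being connected, $u(O)$ lies in a single ball of radius $\ep$. The commutator subgroup of $\pi_1(Z)$ leaves $\phi$ invariant, so it preserves $O$. Hence $[\Gamma_Z,\Gamma_Z]$ preserves the bounded set $u(O)$.
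\end{proof}

\smallskip\noindent\emph{Step 3: induction over general fibers.}

\begin{claim}\label{claim:induction}
Assume that the identity component $H$ of the Zariski closure of $\Gamma_Z$ is semisimple, possibly trivial. Then at a general point of $Z$, the common kernel of the forms in $f^*V$ equals the kernel of $d(a\circ f)$.
\end{claim}

\begin{proof}
The second kernel is contained in the first, because $V$ is pulled back from $A$. We prove the other inclusion by induction on $\dim Z$. If $f^*V=0$, then $a\circ f$ is constant and there is nothing to prove. So assume $f^*V\neq0$.

Suppose that $f^*V$ is dense. The group $\Gamma:=\Gamma_Z\cap H(K)$ has finite index in $\Gamma_Z$ and is Zariski dense in $H$. Its commutator subgroup is Zariski dense in $[H,H]=H$, and it is bounded by Claim \ref{claim:commutator}. By Lemma \ref{lem:normal}, $\Gamma_Z$ is bounded. Then $f^*V=0$ by Theorem \ref{thm:KE}(iii), a contradiction.

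So $f^*V$ is not dense. By Lemma \ref{lem:dense}, its foliation has a non-constant rational first integral. After blowing up $Z$, which does not change $\Gamma_Z$, and taking a Stein factorization, we obtain a fibration $Z\to C$ onto a curve that is constant on the leaves.

Let $Y$ be a general fiber. The image of $\pi_1(Y)$ is normal in $\pi_1(Z)$. So the identity component of the Zariski closure of $\Gamma_Y$ is normal in $H$, and is thus semisimple. At a general point $z\in Y$, the common kernel of $f^*V$ in $T_zZ$ lies in $T_zY$. By the induction hypothesis for $Y$, it is killed by $d(a\circ f)$.
\end{proof}

The image of $\pi_1(X')$ has finite index in $\pi_1(X)$, so Claim \ref{claim:induction} applies to $Z=X'$. It shows that the generic rank of $V$ is $\dim a(X')=\dim S_\varrho$. Since $\dim V\le\dim\bA=\rank_KG$, we get the bound in (i). The pullback of $T_\varrho$ to $X'$ is the sum of the forms $i\eta\wedge\bar\eta$, where $\eta$ runs over the spectral one-forms. So $T_\varrho$ is strictly positive at a general point of $S_\varrho$. This proves (i).

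\smallskip\noindent\emph{Step 4: proof of {\rm(ii)}.}
The image $\Upsilon$ of the fundamental group of a general fiber of $s_\varrho$ is bounded and normal in $\varrho(\pi_1(X))$. If it were infinite, it would be Zariski dense in the almost simple group $G$, and Lemma \ref{lem:normal} would make $\varrho$ bounded. So $\Upsilon$ is finite. If $\varrho$ is big, the general fiber must then be a point.
\end{proof}

\begin{rem}
Let $K$ have characteristic zero, let $G$ be almost simple, and let $\varrho$ be Zariski dense and unbounded. By \cite[Proposition 2.5]{CDY22}, after a finite \'etale cover and a birational modification, $\varrho$ is the pullback of a big representation under a fibration $X\to Y$. Theorem \ref{thm:zuo} gives $\dim Y\le\rank_KG$. So the factorization theorem of \cite{DYK23} holds without its hypothesis on subvarieties. The induction above visits only general fibers, whose monodromy groups are subnormal.
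\end{rem}

\subsection{Representations in positive characteristic}

\begin{cor}\label{cor:charp}
Let $X$ be a smooth complex projective variety and $\varrho:\pi_1(X)\to\GL_N(k)$ a representation, where $k$ has characteristic $p>0$. After a finite \'etale cover, there is a fibration $X\to S$ with $\dim S\le N-1$ such that $\varrho$ has virtually solvable image on a general fiber. If the Zariski closure of $\varrho(\pi_1(X))$ is semisimple, this image is finite.
\end{cor}

\begin{proof}
We may assume that $k$ is algebraically closed and, after a finite \'etale cover, that the Zariski closure $G$ is connected. The adjoint group of the quotient of $G$ by its radical is a product $\prod G_i$ of simple groups, with $\sum\rank G_i\le N-1$. Let $\varrho_i$ be the induced Zariski dense representation in $G_i$, and fix a linear embedding of $G_i$. These data are defined over a finitely generated field $k_0$.

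The elements of $k_0$ that are algebraic over $\bF_p$ form a finite field. Suppose that the characteristic polynomials of all the $\varrho_i(\gamma)$ had their coefficients in it. Then the characteristic polynomial would be constant on the connected group $G_i$, and $G_i$ would be unipotent. So some coefficient $c$ is transcendental over $\bF_p$.

We now use an argument of Tits \cite[Lemma 4.1]{Tit72}. Complete $c^{-1}$ to a transcendence basis of $k_0$. Since $\bF_p(\!(x)\!)$ has infinite transcendence degree, we can embed $k_0$ in a finite extension $K_i$ of it, sending $c^{-1}$ to $x$. Then $|c|>1$, so $\varrho_i$ is unbounded in $G_i(K_i)$.

By Theorem \ref{thm:zuo}, $\dim S_{\varrho_i}\le\rank G_i$, and $\varrho_i$ has finite image on a general fiber of $s_{\varrho_i}$. Let $X\to S$ be the Stein factorization of $\prod s_{\varrho_i}$. Then $\dim S\le N-1$, and a general fiber has finite image in $\prod G_i$. The kernel of $G(k)\to\prod G_i(k)$ is solvable, and it is finite when $G$ is semisimple. The corollary follows.
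\end{proof}

\begin{thebibliography}{EKPR12}

\bibitem[ALK00]{ALK00}
J.~A. \'Alvarez L\'opez and Yu.~A. Kordyukov, \emph{Adiabatic limits and spectral sequences for Riemannian foliations}, Geom. Funct. Anal. \textbf{10} (2000), 977--1027.

\bibitem[BBT24]{BBT24}
B.~Bakker, Y.~Brunebarbe and J.~Tsimerman, \emph{The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms}, arXiv:2408.16441.

\bibitem[CDY22]{CDY22}
B.~Cadorel, Y.~Deng and K.~Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225. (Numbering as quoted in \cite{DYK23}.)

\bibitem[Del10]{Del10}
T.~Delzant, \emph{L'invariant de Bieri--Neumann--Strebel des groupes fondamentaux des vari\'et\'es k\"ahl\'eriennes}, Math. Ann. \textbf{348} (2010), 119--125.

\bibitem[DY24]{DY24}
Y.~Deng and K.~Yamanoi, \emph{Linear Shafarevich conjecture in positive characteristic, hyperbolicity and applications}, arXiv:2403.16199.

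\bibitem[DYK23]{DYK23}
Y.~Deng and K.~Yamanoi, \emph{Reductive Shafarevich conjecture}, with an appendix joint with L.~Katzarkov, arXiv:2306.03070.

\bibitem[vdD98]{vdD98}
L.~van den Dries, \emph{Tame topology and o-minimal structures}, London Math. Soc. Lecture Note Ser. 248, Cambridge University Press, 1998.

\bibitem[Eys04]{Eys04}
P.~Eyssidieux, \emph{Sur la convexit\'e holomorphe des rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe}, Invent. Math. \textbf{156} (2004), 503--564.

\bibitem[EKPR12]{EKPR12}
P.~Eyssidieux, L.~Katzarkov, T.~Pantev and M.~Ramachandran, \emph{Linear Shafarevich conjecture}, Ann. of Math. \textbf{176} (2012), 1545--1581.

\bibitem[GS92]{GS92}
M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992), 165--246.

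\bibitem[Kat97]{Kat97}
L.~Katzarkov, \emph{On the Shafarevich maps}, Algebraic geometry (Santa Cruz 1995), Proc. Sympos. Pure Math. 62, Part 2, Amer. Math. Soc., 1997, 173--216.

\bibitem[Mol88]{Mol88}
P.~Molino, \emph{Riemannian foliations}, Progr. Math. 73, Birkh\"auser, 1988.

\bibitem[NR01]{NR01}
T.~Napier and M.~Ramachandran, \emph{Hyperbolic K\"ahler manifolds and proper holomorphic mappings to Riemann surfaces}, Geom. Funct. Anal. \textbf{11} (2001), 382--406.

\bibitem[OAI26a]{OAI26a}
OpenAI, \emph{A surface counterexample to Shafarevich holomorphic convexity}, preprint, September 2026, github.com/openai/math.

\bibitem[OAI26b]{OAI26b}
OpenAI, \emph{A projective fourfold with large fundamental group and non-Stein universal cover}, preprint, October 2026, github.com/openai/math.

\bibitem[Sim93]{Sim93}
C.~Simpson, \emph{Lefschetz theorems for the integral leaves of a holomorphic one-form}, Compositio Math. \textbf{87} (1993), 99--113.

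\bibitem[Tit72]{Tit72}
J.~Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972), 250--270.

\bibitem[Zuo96]{Zuo96}
K.~Zuo, \emph{Kodaira dimension and Chern hyperbolicity of the Shafarevich maps for representations of $\pi_1$ of compact K\"ahler manifolds}, J. Reine Angew. Math. \textbf{472} (1996), 139--156.

\end{thebibliography}

\end{document}
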